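\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,fullpage}
\newcommand{\transp}{{\scriptscriptstyle \top}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\tO}{\tilde O}
\newcommand{\algrule}{\par\noindent\rule{\linewidth}{1pt}\par}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\title{Multistep stochastic mirror descent for high-accuracy\\ convex minimization in subcubic time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the minimization of a Lipschitz convex function over a convex body in $\R^n$ with a known interior ball, using subgradient and separation oracles. The fastest known methods with polylogarithmic dependence on the accuracy are cutting plane methods, which spend $\tO(n^3)$ arithmetic operations outside the oracle. We show that this cubic cost can be avoided. A multistep Stochastic Mirror Descent algorithm computes an approximate solution, together with a confidence interval on the optimal value, using $\tO(n^{4/3})$ oracle calls and $\tO(n^{2.88})$ operations. The cost remains subcubic with $\tO(n^{1+c})$ calls, for every $c>0$. We also obtain a short deterministic method for convex feasibility that makes $\tO(n)$ calls and $\tO(n^3)$ operations without fast matrix multiplication.
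\end{abstract}

\section{Introduction}\label{intro}

We study the convex program
\begin{equation}\label{pb}
f_*=\left\{
\begin{array}{l}
\min\; f(x),\\
x\in X,
\end{array}
\right.
\end{equation}
in which
\begin{itemize}
\item $X\subset\R^n$ is a compact convex set that contains a known ball and is given by a separation oracle; and
\item $f:X\to\R$ is a Lipschitz convex function given by a first-order oracle.
\end{itemize}
We want to solve \eqref{pb} to accuracy $\varepsilon$ at a cost that is polylogarithmic in $1/\varepsilon$ and grows as slowly as possible with $n$. The cost has two parts: the oracle calls, and the arithmetic operations performed between them.

Up to logarithmic factors, the ellipsoid method \cite{NY,Shor} uses $n^2$ calls and $n^4$ operations. Vaidya's method \cite{Vaidya} uses $n$ calls and $n^{\omega+1}$ operations, where $\omega$ is the exponent of matrix multiplication. Lee, Sidford, and Wong \cite{LSW} lowered the number of operations to $n^3$. Jiang, Lee, Song, and Wong \cite{JLSW} then reduced the accompanying factor to a single logarithm, and theirs is the best bound we know of for \eqref{pb}. They argue that every oracle call requires $n^2$ operations, the price of one matrix--vector product, and conjecture that their cubic bound is optimal for the \emph{feasibility} problem. All these methods solve \eqref{pb} by reduction to feasibility. This leaves the question of whether convex minimization itself requires cubic time. We prove that it does not.

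Our method loosely follows the restart pattern of the multistep Stochastic Mirror Descent (SMD) algorithm of Guigues \cite{Guigues}, which applies the restart scheme of \cite{JN} to the SMD method of \cite{NJLS}. There, each step is an SMD run started from the previous output and confined to a smaller ball. An induction over events of high probability shows that the error contracts, and the outcome is a computable confidence interval on the optimal value. The shrinking is justified by uniform convexity, and the randomness belongs to the problem.

Our method differs in both ingredients. First, we create the randomness by drawing the query points from a Gaussian distribution. All the oracle answers needed by a run can then be requested before the run starts, and one rectangular matrix product replaces many matrix--vector products. Second, since $f$ need not be uniformly convex, we shrink the prox-ball only along a few sampled subgradients, and we revoke a shrinkage when the iterates move away from it.

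Several tools come from earlier work. Dilation of the metric along subgradients is due to Shor \cite{Shor}; related updates drive the Online Newton Step \cite{HAK} and the rescaled perceptron \cite{DV}. Old cuts are discarded in \cite{Vaidya,AV}, and target levels and aggregated cuts are standard in bundle methods, see \cite{LNN}. Our query center is a convex combination of two sequences, as in accelerated methods \cite{Nesterov}. Subgradients at randomly perturbed points are used in \cite{BLO,DBW,BJLLS}, and they are reused at nearby centers in \cite{Resque}; the bounds in \cite{DBW,BJLLS,Resque} are polynomial in $1/\varepsilon$. Low-rank updates are batched by rectangular matrix multiplication in \cite{CLS,JLSW}.

Our results are as follows.
\begin{itemize}
\item[(A)] Problem \eqref{pb} can be solved with $\tO(n^{4/3})$ oracle calls and $\tO(n^{2.88})$ operations. For every $0<\theta\le 1/10$, it can also be solved with $\tO(n^{1+2\theta})$ calls and $\tO(n^{3-\theta+o(1)})$ operations (Theorem \ref{main}).
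\item[(B)] A submodular function with polynomially bounded integer values can be minimized with $\tO(n^{7/3})$ evaluations and $\tO(n^{2.88})$ further operations (Corollary \ref{sfm}). The corresponding bounds of \cite{LSW} are $\tO(n^2)$ and $\tO(n^3)$.
\item[(C)] The feasibility problem can be solved with $\tO(n)$ calls and $\tO(n^3)$ operations by a deterministic method that uses only rank-one updates (Proposition \ref{det}). The methods of \cite{LSW,JLSW} use randomization and fast matrix multiplication.
\end{itemize}
The interior ball is used in an essential way in (A), so the conjecture of \cite{JLSW} on pure feasibility remains open. Our logarithmic factors are also larger than those of \cite{JLSW}, whose method is preferable when $\varepsilon$ is exponentially small in $n$.

Section \ref{class} states the assumptions. Section \ref{md} introduces revocable dilations and proves (C). Section \ref{multi} describes the multistep algorithm and proves (A) and (B). Section \ref{concl} lists open questions.

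Throughout, $B(x,r)$ is the closed Euclidean ball, $\|x\|_A=(x^\transp Ax)^{1/2}$ for $A\succeq0$, and $\Phi$ is the standard normal distribution function. For $M\succ0$ and a subspace $V$ with basis matrix $P$, we put
$$S(M,V)=P(P^\transp MP)^{-1}P^\transp ,\qquad S(M,\{0\})=0 .$$
This matrix $S$ satisfies $S\preceq M^{-1}$, $SMS=S$, $SMx=x$ for $x\in V$, and
\begin{equation}\label{Snorm}
\|g\|_S=\max\{g^\transp x:\;x\in V,\;\|x\|_M\le1\}.
\end{equation}
In particular, $S$ decreases when $M$ increases or $V$ shrinks. The law $\cN(0,S)$ is the standard Gaussian measure of the Euclidean space $(V,\|\cdot\|_M)$.

\section{Class of problems and assumptions}\label{class}

\subsection{Assumptions}

\par\textbf{Assumption 1.} We have $n\ge2$ and $B(0,r)\subseteq X\subseteq B(0,R)$ for known $r,R>0$.\\

\par\textbf{Assumption 2.} At a point $x\in X$, the oracle returns $f(x)$ and a subgradient $f'(x)$ with $\|f'(x)\|_2\le L$, where $L$ is known. At a point $x\notin X$, it returns $g\ne0$ with $g^\transp(y-x)\le0$ for all $y\in X$. The answers are measurable functions of $x$.\\

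We fix $0<\varepsilon\le LR$ and set $\kappa=LR^2/(r\varepsilon)$. The notation $\tO$ hides a fixed power of $\ln(2n\kappa/\eta)$, where $\eta$ is the allowed probability of failure. We count exact operations on real numbers, including square roots and the generation of uniform and normal variables.

Let $\omega(k)$ be the exponent of multiplying an $n\times n^k$ matrix by an $n^k\times n$ matrix. It does not change when the three dimensions are permuted. By \cite{LGU},
\begin{equation}\label{fmm}
\omega(k)=2\ \mbox{ for }0\le k\le0.31,\qquad \omega(1/2)<2.045 .
\end{equation}

\subsection{Level sets and cuts}

Fix a target value $\tau\in[f(0)-LR,f(0)]$. For $s\ge0$, define the compact convex set
$$K_s=\big\{(1+s)x:\;x\in X,\;(1+s)(f(x)-\tau)\le4LRs\big\}.$$
Thus $K_0=\{x\in X: f(x)\le\tau\}$. Since $f-\tau\le2LR$ on $X$, we have $K_s=(1+s)X$ for $s\ge1$.

\begin{lemma}\label{cuts}
(i) Given $x\in\R^n$ and $s>0$, one oracle call and $O(n)$ operations either show that $x\in K_s$, or show that $x\notin K_s$ and produce an affine function $\ell_x$ with
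$$\ell_x(x)\ge s,\qquad \ell_x\le s'\mbox{ on }K_{s'}\mbox{ for every }s'\ge0 .$$
(ii) If $\tau\ge f_*+\varepsilon$, then $K_0$ contains a ball of radius $r_0=R/(2\kappa)$.
\end{lemma}
\begin{proof}
(i) Call the oracle at $\bar x=x/(1+s)$. If $\bar x\notin X$, the answer $g$ satisfies $g^\transp\bar x\ge r\|g\|_2>0$, and $\ell_x(y)=g^\transp y/(g^\transp\bar x)-1$ has both properties.

If $\bar x\in X$, the value $f(\bar x)$ decides whether $x\in K_s$. Suppose that $x\notin K_s$, and let $A(y)=f(\bar x)-\tau+f'(\bar x)^\transp(y-\bar x)$. Then $A\le f-\tau$ on $X$, and $A(0)\le LR$. The quantity
$$A(y)+s'A(0)=(1+s')A\big(y/(1+s')\big)$$
is at most $4LRs'$ for $y\in K_{s'}$, and it exceeds $4LRs$ for $(y,s')=(x,s)$. We can therefore take $\ell_x=A/(4LR-A(0))$.

(ii) Let $x_*$ solve \eqref{pb} and let $e=\varepsilon/(2LR)$. The ball $(1-e)x_*+eB(0,r)$ lies in $X$, and $f\le f_*+2eLR\le\tau$ on it.
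\end{proof}
We call $\ell_x$ the \emph{cut} at $x$ and write $g_x$ for its gradient.

\subsection{Examples}\label{examples}
\begin{enumerate}
\item Linear optimization over a convex body, given a separation oracle and an interior ball, is of the form \eqref{pb}. So is the minimization of a Lipschitz convex function over a ball or a box.
\item Let $F$ be an integer-valued submodular function on the subsets of $\{1,\dots,n\}$, with $F(\emptyset)=0$ and $|F|\le F_{\max}$, where $F_{\max}\ge1$. Its Lov\'asz extension $f$ is convex on $[0,1]^n$ and has the same minimum as $F$. The value $f(x)$ is a convex combination of the values of $F$ on a chain of sets obtained by sorting the coordinates of $x$, and the $n$ increments of $F$ along this chain form a subgradient \cite{Lovasz}. After centering the cube, the assumptions hold with $r=1/2$, $R=\sqrt n/2$, and $L=2F_{\max}\sqrt n$.
\end{enumerate}

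\section{Mirror descent with revocable dilations}\label{md}

\subsection{Updates and potential function}

The state of our methods includes a point $v$ and a list $\cT$ of affine functions, which we call \emph{slabs}. Writing $c_t$ for the gradient of $t\in\cT$, we use the distance-generating function $\frac12\|x\|_H^2$, where
$$H=R^{-2}I+\sum_{t\in\cT}c_tc_t^\transp .$$
Note that $|t(x)-t(x')|\le\|x-x'\|_H$ for $t\in\cT$. The state is modified by three operations.
\begin{enumerate}
\item A \emph{single update} with a vector $a$ replaces $v$ by $v_+=v-H^{-1}a$ and appends to $\cT$ the slab $t(x)=\frac12a^\transp(x-v_+)$.
\item A \emph{block update} uses a function $q=q_0+\frac12\sum_{t\in\cT'}t^2$, where $q_0$ is affine and $\cT'$ is a list of slabs. It replaces $v$ by the minimizer $v_+$ of $Q(x)=\frac12\|x-v\|_H^2+q(x)$ over $\R^n$ and appends $\cT'$ to $\cT$.
\item \emph{Cleaning} deletes from $\cT$ every slab with $|t(v)|>1/2$.
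\end{enumerate}
For a fixed reference point $y$, we measure progress by
$$\Psi=\frac{\|v-y\|_2^2}{2R^2}+\sum_{t\in\cT}\Big[|t(y)|-t(v)t(y)+\tfrac12t(v)^2\Big].$$

\begin{lemma}\label{pot}
\begin{itemize}
\item[(i)] If $|t(v)|\le1$ for all $t\in\cT$, then $\Psi\ge0$, and each deletion made by cleaning decreases $\Psi$ by at least $1/8$.
\item[(ii)] If $a^\transp(v-y)\ge A-B$ with $A,B\ge0$, a single update increases $\Psi$ by at most $-\frac12A+\frac32B+\|a\|_{H^{-1}}^2$.
\item[(iii)] A block update increases $\Psi$ by exactly $q_0(y)+\sum_{t\in\cT'}|t(y)|-Q(v_+)$.
\end{itemize}
\end{lemma}
\begin{proof}
If $|t(v)|\le1$, the term of $\Psi$ indexed by $t$ is at least $\frac12t(v)^2$. This gives (i).

For a fixed list, $\Psi-\frac12\|v-y\|_H^2$ does not depend on $v$. Moving $v$ to $v_+$ therefore changes $\Psi$ by
\begin{equation}\label{move}
(v_+-y)^\transp H(v_+-v)-\tfrac12\|v_+-v\|_H^2 .
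\end{equation}
For (ii), let $p=a^\transp(v_+-y)\ge A-B-\|a\|_{H^{-1}}^2$. Then \eqref{move} equals $-p-\frac12\|a\|_{H^{-1}}^2$, and the new slab adds $\frac12|p|$. The function $p\mapsto-p+\frac12|p|$ is nonincreasing and subadditive, so its value is at most $-\frac12A+\frac32(B+\|a\|^2_{H^{-1}})$.

For (iii), we have $H(v_+-v)=-\nabla q(v_+)$, so \eqref{move} equals
$$q_0(y)-q_0(v_+)+\sum_{t\in\cT'}t(v_+)\big(t(y)-t(v_+)\big)-\tfrac12\|v_+-v\|_H^2 .$$
Adding the terms of $\Psi$ indexed by $\cT'$ gives the claim.
\end{proof}

\subsection{A deterministic algorithm for feasibility}

Let $K\subseteq B(0,R)$ be a convex set, given by a separation oracle, that contains an \emph{unknown} ball $B(y,r)$.

\algrule
\textbf{Algorithm 1: mirror descent with revocable dilations.}
\par\textbf{Initialization.} Set $v=0$ and $\cT=\emptyset$.
\par\textbf{Loop.} While $v\notin K$, obtain a separating vector $g$ at $v$, make a single update with $a=g/(4\|g\|_{H^{-1}})$, and clean.
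\par\textbf{Output:} $v$.
\algrule

\begin{prop}\label{det}
Algorithm 1 stops after $O(n\ln(2R/r))$ oracle calls and $O(n^3\ln^2(2R/r))$ operations.
\end{prop}
\begin{proof}
Suppose that $k\ge1$ updates are made and $D$ slabs are deleted. Each move has $H$-norm $1/4$, so $|t(v)|\le3/4$ for all slabs at all times. Since $a^\transp(v-y)\ge r\|a\|_2$ and initially $\Psi\le1/2$, Lemma \ref{pot} gives
$$\frac D8+\frac r2\sum\|a\|_2\le\frac12+\frac k{16},$$
where the sum is over all updates. Hence at least $k/2-4$ slabs survive, and their gradients satisfy $\sum\|c_t\|_2\le k/r$.

Rebuild the final matrix $H$ by adding the survivors in their order of creation. The survivors that precede $t$ were all in the list when $t$ was created, and at that time $\|c_t\|^2_{H^{-1}}=1/64$. Each survivor therefore multiplies the determinant by at least $65/64$.

On the other hand, the singular values $\sigma_i$ of the matrix with columns $Rc_t$ sum to at most $Rk/r$. By $1+\sigma^2\le(1+\sigma)^2$ and concavity of the logarithm,
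$$\Big(\frac k2-4\Big)\ln\frac{65}{64}\le\ln\det(R^2H)=\sum_{i=1}^n\ln(1+\sigma_i^2)\le2n\ln\Big(1+\frac{Rk}{rn}\Big).$$
This forces $k=O(n\ln(2R/r))$. Each of the at most $2k$ rank-one updates of $H^{-1}$ costs $O(n^2)$, and evaluating all slabs at a point costs $O(nk)$.
\end{proof}

\section{Multistep Stochastic Mirror Descent}\label{multi}

Algorithm 1 pays $n^2$ operations for each slab. We now create about $n^\theta$ slabs for nearly the same price, where $0<\theta\le1/6$ is fixed.

\subsection{Description of the algorithm}

Let $\alpha>0$ be a small absolute constant with $1/\alpha$ an integer. Until Subsection \ref{cost}, constants hidden in $O(\cdot)$ do not depend on $\alpha$. We set
\begin{equation}\label{param}
\begin{array}{llll}
\Lambda=\lceil\alpha^{-1}\ln(2n\kappa)\rceil,& m=\lceil n^\theta\rceil\Lambda,&\gamma=\alpha^3/(2m),& N=2m/\gamma,\\[2pt]
\delta=\gamma/(2\Lambda),&\rho=\delta/\sqrt n,&\lambda=\rho/\Lambda,& b=\lceil\Lambda^2/\delta\rceil,\\[2pt]
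T_0=\lceil\Lambda/\lambda\rceil,&\multicolumn{3}{l}{T=\lceil\alpha^{-3}\Lambda(n/m+mT_0)\rceil .}
\end{array}
\end{equation}
Note that $N\gamma^2=\alpha^3$. Since $1/\alpha\le\Lambda$ and $n\kappa\le e^{\alpha\Lambda}$, for small $\alpha$ the numbers $n$, $\kappa$, $1/\alpha$, the parameters \eqref{param}, and their reciprocals are all at most $e^{\Lambda/100}$.

Besides $(v,\cT,H)$, we maintain a point $\mu$, a level $s$, a subspace $V$, and a matrix $M$. The matrix $M$ is defined like $H$, but from all slabs ever appended to $\cT$, deleted or not. With $S=S(M,V)$ we thus have $S\preceq M^{-1}\preceq H^{-1}$, and $S$ decreases over time. The aim is to lower $s$ while preserving
\begin{equation}\label{inv}
\PP(\mu+\rho Z\in K_s)\ge\tfrac12,\qquad Z\sim\cN(0,S).
\end{equation}

Each step begins with the following SMD run, in which $v,H,M,V,\mu$, and $s$ are fixed. We write $s_+=(1-\lambda)s$ and $\nu=\cN((1-\lambda)\mu+\lambda v,\rho^2S)$. The run builds a function $q=q_0+\frac12\sum_{t\in\cT'}t^2$, which at every moment determines
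$$z=\mathop{\rm argmin}_{x\in v+V}\Big\{\tfrac12\|x-v\|_M^2+q(x)\Big\},\quad\phi=\nabla q(z),\quad\tilde M=M+\sum_{t\in\cT'}c_tc_t^\transp,\quad\tilde S=S(\tilde M,V).$$
A point $x$ is \emph{active} if $x\notin K_{s_+}$ and its cut at level $s_+$ satisfies $\ell_x(z)\ge-\gamma\|g_x\|_{\tilde S}$.

\algrule
\textbf{Algorithm 2: Stochastic Mirror Descent with random dilations.}
\par\textbf{Initialization.} Draw $N$ blocks of $b$ points, all independently from $\nu$, and apply Lemma \ref{cuts}(i) at level $s_+$ to each point. Set $q=0$ and $\cT'=\emptyset$.
\par\textbf{Loop.} For $j=1,\dots,N$:
\begin{enumerate}
\item[1)] If block $j$ has no active point, stop with status \emph{level}. Otherwise let $g=g_x$ for its first active point $x$, and let $z_j=z$.
\item[2)] Add $a_j^\transp(\cdot-z_j)$ to $q_0$, where $a_j=\sigma g$. This moves $z$ to $z_j-\tilde Sa_j$. Here $\sigma$ is the smallest positive number for which $\|a_j\|_{\tilde S}=\gamma$ or the new $\phi$ satisfies $\|\phi\|_{H^{-1}}=\alpha$. If the latter holds, stop with status \emph{aggregate}.
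\item[3)] With probability $\gamma$, independently of the past, add to $\cT'$ the slab $t(x)=(\alpha/\gamma)\,a_j^\transp(x-z)$. This changes neither $z$ nor $\phi$.
\item[4)] If $|\cT'|=m$, or $|t(z)|>3/4$ for some $t\in\cT'$, or $j=N$, stop with status \emph{plain}.
\end{enumerate}
\par\textbf{Outputs:} the status, $q$, $\cT'$, $z$, and $\phi$.
\algrule

In 2), $\phi$ changes by $\sigma(g-(\tilde M-M)\tilde Sg)$, so $\sigma$ is found by solving a quadratic equation. It exists whenever $g\ne0$: if $\tilde Sg=0$, the change of $\phi$ is $\sigma g$. If $g=0$, then $K_0$ is empty by Lemma \ref{cuts}(i), and Algorithm 3 below gives up.

\algrule
\textbf{Algorithm 3: multistep Stochastic Mirror Descent with target $\tau$.}
\par\textbf{Initialization.} Set $v=\mu=0$, $\cT=\emptyset$, $M=R^{-2}I$, $V=\R^n$, and $s=R/r$.
\par\textbf{Loop.} Repeat the following step until $T_0$ steps have had status \emph{level}. Give up if the number of steps reaches $T$ or the number of deleted slabs exceeds $T$.
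\begin{enumerate}
\item[1)] Run Algorithm 2.
\item[2)] If the status is \emph{level}, let $V'=\{x\in V:c_t^\transp x=0\ \forall t\in\cT'\}$, and let $V''$ be its $M$-orthogonal complement in $V$. For $w\in V''$, put
$$\mu_w=(1-\lambda)(\mu+\rho w)+\lambda z .$$
Draw independently $b$ candidates $w\sim\cN(0,S(M,V''))$ and $b^2$ test vectors $Z'\sim\cN(0,S(M,V'))$. Select a candidate for which the number of test vectors with $\mu_w+\rho Z'\in K_{s_+}$ is largest. Set $(\mu,s,V)\leftarrow(\mu_w,s_+,V')$.
\item[3)] If the status is \emph{aggregate}, discard $\cT'$ and make a single update with $a=\phi/64$. Otherwise make a block update with $q$. Add $c_tc_t^\transp$ to $M$ for every appended slab, and clean.
\end{enumerate}
\par\textbf{Output:} $\mu/(1+s)$.
\algrule

In the next two subsections we assume that $\tau\ge f_*+\varepsilon$. The reference point $y$ is the center of the ball given by Lemma \ref{cuts}(ii).

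\subsection{Number of steps}

For each iteration of Algorithm 2 that reaches 2), put $G_j=\gamma^2+a_j^\transp(z_j-y)$. For a given step, put
$$G=\sum_jG_j,\qquad W=\sum_{t\in\cT'}|t(y)| .$$
The cut used in iteration $j$ is at most $-r_0\|g\|_2$ at $y$ and at least $-\gamma\|g\|_{\tilde S}$ at $z_j$. Since $\|a_j\|_{\tilde S}\le\gamma$, it follows that
\begin{equation}\label{gain}
G_j\ge r_0\|a_j\|_2\ge0,\qquad q_0(y)\le\alpha^3-G .
\end{equation}
An aggregate step is called \emph{deep} if $\|\phi\|_S\ge\alpha/2$, and \emph{corrective} otherwise.

\begin{lemma}\label{step}
At all times, $|t(v)|\le1$ for all $t\in\cT$. Before cleaning, a step increases $\Psi$ by at most
$$-\frac G{128}+W+\left\{\begin{array}{ll}-2^{-11}\alpha^2&\mbox{if the step is deep},\\ \alpha^2&\mbox{otherwise}.\end{array}\right.$$
A plain step that ends with $|t(z)|>3/4$ for some $t\in\cT'$ deletes at least one slab.
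\end{lemma}
\begin{proof}
Here $v,H,M,V,S$ have their values at the start of the step. The vector $M(z-v)+\phi$ is orthogonal to $V$, so $z-v=-S\phi$ and
\begin{equation}\label{disp}
\|z-v\|_H\le\|z-v\|_M=\|\phi\|_S\le\|\phi\|_{H^{-1}}\le\alpha .
\end{equation}
Each iteration moves $z$ by at most $\gamma$ in the norm $\|\cdot\|_{\tilde M}$. Hence $|t(z)|\le3/4+\gamma$ for $t\in\cT'$.

Each iteration also lowers the minimum value in the definition of $z$ by $\frac12\|a_j\|_{\tilde S}^2\le\frac12\gamma^2$, so $\frac12\|z-v\|_M^2+q(z)\ge-\frac12\alpha^3$. Let $\bar q(x)=q(z)+\phi^\transp(x-z)$ be the tangent of $q$ at $z$. Then
\begin{equation}\label{tangent}
\begin{array}{l}
\bar q(v)=q(z)+\|\phi\|_S^2\ge\frac12\|\phi\|_S^2-\frac12\alpha^3,\\[3pt]
\bar q(y)=q_0(y)+\sum_{t\in\cT'}\big[t(z)t(y)-\frac12t(z)^2\big]\le\alpha^3-G+W .
\end{array}
\end{equation}

Consider first a block update. Since $q\ge\bar q$,
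$$Q(v_+)\ge\bar q(v)-\tfrac12\|\phi\|_{H^{-1}}^2\ge-\tfrac12(\alpha^3+\alpha^2).$$
By Lemma \ref{pot}(iii) and \eqref{gain}, $\Psi$ increases by at most $-G+W+\alpha^2$. Let $H_+\succeq H$ be the Hessian of $Q$. By \eqref{disp},
$$\|v_+-z\|_{H_+}=\|H(z-v)+\phi\|_{H_+^{-1}}\le2\alpha,\qquad\|v_+-v\|_H\le3\alpha .$$
So old slabs have $|t(v_+)|\le1/2+3\alpha$, and new slabs have $|t(v_+)-t(z)|\le2\alpha$. This proves the first and last claims for block updates.

In an aggregate step, $v$ moves by $\alpha/64$ in the norm $\|\cdot\|_H$ and the new slab vanishes at $v_+$, so the first claim holds again. By \eqref{tangent},
$$\phi^\transp(v-y)=\bar q(v)-\bar q(y)\ge\big(G+\tfrac12\|\phi\|_S^2\big)-\big(W+\tfrac32\alpha^3\big).$$
By Lemma \ref{pot}(ii), the increase of $\Psi$ is at most
$$-\frac G{128}+W-\frac{\|\phi\|_S^2}{256}+\frac{9\alpha^3}{256}+\frac{\alpha^2}{4096}.$$
For small $\alpha$, the last three terms sum to at most $\alpha^2$, and to at most $-2^{-11}\alpha^2$ if $\|\phi\|_S\ge\alpha/2$.
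\end{proof}

\begin{prop}\label{count}
Algorithm 3 gives up with probability $O(\alpha)$.
\end{prop}
\begin{proof}
Let $\bar G$ and $\bar W$ be the sums of $G$ and $W$ over all steps. Let $D$ be the number of deleted slabs, $T_1$ the number of deep steps, and $T_2$ the number of other steps, so that $T_1+T_2\le T$.

These variables are bounded. Indeed, the formula for the change of $\phi$ gives $\|a_j\|_2\le(2\alpha+\gamma)\lambda_{\max}(\tilde M)^{1/2}$, so by induction all iterates and matrices are bounded by a deterministic constant.

\emph{The potential.} The slab that iteration $j$ may create satisfies
$$|t(y)|=(\alpha/\gamma)|G_j-2\gamma^2|\le(\alpha/\gamma)(G_j+2\gamma^2).$$
It is created with probability $\gamma$, after $G_j$ is determined. Therefore $\E\bar W\le\alpha\E\bar G+2\alpha^4T$. Initially $\Psi\le1/2$, and $\Psi\ge0$ at the end. For $\alpha\le1/256$, Lemmas \ref{pot}(i) and \ref{step} thus give
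\begin{equation}\label{master}
\frac{\E\bar G}{256}+\frac{\E D}8+2^{-11}\alpha^2\,\E T_1\le\frac12+\alpha^2\,\E T_2+2\alpha^4T .
\end{equation}
As $T\ge\alpha^{-3}$, both $\E\bar G$ and $\E D$ are $O(\alpha^2T)$.

Let $\mathcal E$ be the event that $\bar G\le T$ and that no run completes $N$ coin tosses with fewer than $m$ successes. By the inequalities of Markov and Chernoff,
$$\PP(\mathcal E^c)\le O(\alpha^2)+Te^{-m/4}=O(\alpha).$$
We now bound $T_2$ on $\mathcal E$.

Let $c_1,c_2,\dots$ be the gradients of all slabs appended to $\cT$, in order of creation. Let $\bar H,\bar M,\bar V$ be the final values of $H,M,V$. In any step, the norms of the appended gradients sum to at most $(1+\alpha/\gamma)\sum_j\|a_j\|_2$, which is at most $G/(\gamma r_0)$ by \eqref{gain}. On $\mathcal E$, we obtain
\begin{equation}\label{eig}
I\preceq R^2\bar M\preceq\big(1+(2\kappa T/\gamma)^2\big)I\preceq e^\Lambda I .
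\end{equation}
Put $M_i=R^{-2}I+\sum_{k<i}c_kc_k^\transp$ and $\sigma_i=\|c_i\|^2_{S(M_i,V_i)}$, where $V_i\supseteq\bar V$ is the subspace at the start of the step that creates $c_i$. Then $\sigma_i=\alpha^2$ for a slab of a block update, and $\sigma_i=2^{-14}\|\phi\|_S^2\le\alpha^2$ for a slab of a single update.

\emph{Level and plain steps.} There are at most $T_0$ level steps. On $\mathcal E$, a plain step either deletes a slab or appends $m$ slabs. Each appended slab multiplies $\det M$ by at least $1+\alpha^2$. By \eqref{eig}, there are at most $D+2n\Lambda/(\alpha^2m)$ plain steps.

\emph{Corrective steps.} We bound $\ln\det(R^2\bar M)$ in two ways. By \eqref{Snorm}, adding $c_ic_i^\transp$ multiplies the determinant of the restriction of $M_i$ to $\bar V$ by at most $1+\sigma_i$. The codimension of $\bar V$ is at most $mT_0$. Eigenvalue interlacing and \eqref{eig} then give
\begin{equation}\label{up}
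\ln\det(R^2\bar M)\le\sum_i\ln(1+\sigma_i)+mT_0\Lambda .
\end{equation}
Next, define $\hat H_i$ like $M_i$, but using only slabs that survive to the end. Then
\begin{equation}\label{low}
\ln\det(R^2\bar M)\ge\ln\det(R^2\bar H)=\sum_{i\ \rm survives}\ln\big(1+\|c_i\|^2_{\hat H_i^{-1}}\big).
\end{equation}
Since $\hat H_i\preceq M_i$, every term of \eqref{low} is at least the corresponding term of \eqref{up}. If $c_i$ comes from a corrective step, then $\hat H_i\preceq H$ for the matrix $H$ of that step. Hence $\|c_i\|^2_{\hat H_i^{-1}}\ge2^{-14}\alpha^2$, whereas $\sigma_i\le2^{-16}\alpha^2$, and the two terms differ by at least $2^{-15}\alpha^2$. The deleted slabs contribute at most $\alpha^2D$ to \eqref{up}. The number of corrective steps is therefore at most
$$D+2^{15}\big(D+\alpha^{-2}mT_0\Lambda\big).$$

\emph{Conclusion.} By the choice of $T$, we have $T_2=O(D+\alpha T)$ on $\mathcal E$. So $\E T_2=O(\alpha T)$, and \eqref{master} gives $\E T_1=O(\alpha T)$. By Markov's inequality, the events $\{T_1+T_2=T\}$ and $\{D>T\}$ have probability $O(\alpha)$.
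\end{proof}

\subsection{Quality of the solution}

We need two properties of Gaussian measures.

\begin{lemma}\label{gauss}
\begin{itemize}
\item[(i)] Let $K$ be compact and convex, and let $0\preceq\Sigma'\preceq\Sigma$. If $\cN(\mu,\Sigma)$ gives $K$ mass at least $1/2$, then so does $\cN(\mu,\Sigma')$. In particular, $\mu\in K$.
\item[(ii)] If a closed subset of a Euclidean space has standard Gaussian measure $h$, then its closed $\delta$-neighborhood has measure at least $\min\{(1+\delta/3)h,\,3/4\}$.
\end{itemize}
\end{lemma}
\begin{proof} The proof is given in the Appendix. \end{proof}

\begin{prop}\label{quality}
With probability $1-O(\alpha)$, Algorithm 3 returns a point $x\in X$ with $f(x)\le\tau+\varepsilon$.
\end{prop}
\begin{proof}
We show by induction that \eqref{inv} holds after every step, outside an event of probability at most $\alpha$. We use the bound $\PP(\|\zeta\|_2>\Lambda\sqrt n)\le e^{-\Lambda}$ for a standard Gaussian vector $\zeta$ of dimension at most $n$.

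Initially $K_s\supseteq B(0,R)$ and $\rho\Lambda\sqrt n\le1$, so \eqref{inv} holds. A plain or aggregate step leaves $\mu$ and $s$ unchanged and decreases $S$, so it preserves \eqref{inv} by Lemma \ref{gauss}(i).

Consider a level step, and let $\mathcal A$ be the set of active points when Algorithm 2 stops. Given the state at the start of the step, block $j$ is independent of the active set of iteration $j$. If that set has $\nu$-measure above $\alpha\delta$, the block misses it with probability at most $(1-\alpha\delta)^b\le e^{-\Lambda}$. Excluding an event of total probability at most $TNe^{-\Lambda}$, we may thus assume that
$$\nu(\mathcal A)\le\alpha\delta .$$
Condition on the outcome of the run. Below, norms and scalar products on $V$ are those of $M$. Let $w$ and $Z'$ be independent standard Gaussian vectors of $V''$ and $V'$, and let $x'=\mu_w+\rho Z'$.

\emph{The point $x'$ is rarely active.} We can write
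$$x'=(1-\lambda)\mu+\lambda v+\rho Y,\qquad Y=Y_0+\frac{z-v}\Lambda,\qquad Y_0=(1-\lambda)w+Z' .$$
The density of the law of $Y$ relative to the standard Gaussian measure of $V$, evaluated at $Y$, is
$$(1-\lambda)^{-\dim V''}\exp\big(\tfrac12\|Y\|^2-\tfrac12\|w+Z'\|^2\big).$$
We have $\dim V''\le m$, $\lambda m\le1/2$, $\|Y_0\|\le\|w+Z'\|$, and $\|z-v\|\le\alpha$ by \eqref{disp}. So the density is at most $e^3$ unless $\langle Y_0,z-v\rangle>\Lambda$, an event of probability at most $e^{-\Lambda}$. Define
$$\beta(w)=\PP\big(x'\in\mathcal A\mbox{ or }\|Z'\|>\Lambda\sqrt n\;\big|\;w\big).$$
For small $\alpha$, we have shown that
\begin{equation}\label{beta}
\E\beta(w)\le e^3\alpha\delta+2e^{-\Lambda}\le\delta/200 .
\end{equation}

\emph{Inactive points reach the lower level.} Suppose that $x'\notin\mathcal A$ and $\|Z'\|\le\Lambda\sqrt n$. Suppose also that
$$p=\mu+\rho(w+Z'+u)\in K_s\quad\mbox{for some }u\in V'\mbox{ with }\|u\|\le\delta .$$
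We claim that $x'\in K_{s_+}$. We have $x'=(1-\lambda)p+\lambda p'$, where
$$p'=z+\rho Z'-(1-\lambda)\Lambda u .$$
The vector $p'-z$ lies in $V'$, where the quadratic forms $\tilde M$ and $M$ agree, and its norm is at most $\rho\Lambda\sqrt n+\Lambda\delta=\gamma$. If $x'\notin K_{s_+}$, then \eqref{Snorm} and the inactivity of $x'$ give
$$\ell_{x'}(p')\le\ell_{x'}(z)+\gamma\|g_{x'}\|_{\tilde S}<0 .$$
Since $\ell_{x'}(p)\le s$, this yields $\ell_{x'}(x')<s_+$, contradicting Lemma \ref{cuts}(i). The claim follows.

\emph{Good candidates are frequent.} Let
$$h(w)=\PP(\mu+\rho(w+Z')\in K_s\,|\,w),\qquad h_+(w)=\PP(x'\in K_{s_+}\,|\,w).$$
The claim and Lemma \ref{gauss}(ii), applied in $V'$, show that
$$h_+(w)+\beta(w)\ge\min\{(1+\delta/3)h(w),\,3/4\}.$$
Call $w$ \emph{good} if $h_+(w)\ge1/2+\delta/20$. If $w$ is not good and $\beta(w)<1/5$, the left-hand side is below $3/4$, and so
$$h(w)\le\frac{1/2+\delta/20}{1+\delta/3}+\beta(w)\le\frac12-\frac\delta{20}+5\beta(w).$$
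The resulting bound on $h(w)$ is trivial if $\beta(w)\ge1/5$. By the induction hypothesis, $\E h(w)\ge1/2$. With \eqref{beta}, we get
$$\PP(w\mbox{ is good})\ge\frac\delta{20}-5\,\E\beta(w)\ge\frac\delta{40}.$$

Hence one of the $b$ candidates is good, except with probability $e^{-\Lambda}$. By Hoeffding's inequality, the $b^2$ test vectors estimate $h_+$ within $\delta/40$ at all candidates, except with probability $be^{-\Lambda}$. The selected candidate then satisfies $h_+(w)\ge1/2$. Since the new slabs do not change $M$ on $V'$, this is \eqref{inv} for the new state.

The excluded events have total probability at most $T(N+b+1)e^{-\Lambda}\le\alpha$. By Proposition \ref{count}, with probability $1-O(\alpha)$ the algorithm completes $T_0$ level steps and \eqref{inv} holds at the end. Then $s\le e^{-\Lambda}R/r\le\varepsilon/(4LR)$, and $\mu\in K_s$ by Lemma \ref{gauss}(i). The definition of $K_s$ gives the result.
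\end{proof}

\subsection{Running time and confidence interval}\label{cost}

We now fix $\alpha$ so small that all the preceding estimates hold and the probability in Proposition \ref{quality} is at least $1/2$. We also fix a number $\bar\omega>\omega(3\theta)$.

\begin{lemma}\label{time}
For every target $\tau$, Algorithm 3 makes $\tO(n^{1+2\theta})$ oracle calls and $\tO(n^{1-\theta+\bar\omega})$ further operations.
\end{lemma}
\begin{proof}
We have $m,b=\tO(n^\theta)$, $N=\tO(n^{2\theta})$, and $T_0=\tO(n^{1/2+\theta})$. Since $\theta\le1/6$, it follows that $T=\tO(n^{1-\theta})$. At most $mT=\tO(n)$ slabs are ever appended. A step makes at most $Nb+b^3=\tO(n^{3\theta})$ oracle calls, which gives the first bound.

We store $H$, $H^{-1}$, $S$, and all appended slabs. A deletion is a rank-one update of $H$ and $H^{-1}$, and at most $T$ deletions are carried out. It remains to show that the rest of a step costs $\tO(n^{\bar\omega})$. Call a matrix product \emph{thin} if two of its dimensions are $\tO(n)$ and the third is $\tO(n^{3\theta})$. A thin product costs $\tO(n^{\bar\omega})$.

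\emph{Sampling.} If $\zeta_0\in\R^n$ and $\zeta_1,\zeta_2,\ldots\in\R$ are independent and standard normal, then $S(\zeta_0/R+\sum_i\zeta_ic_i)$ has covariance $SMS=S$. So two thin products generate all the $\cN(0,S)$ vectors of the step. Two more give $Sg_x$ and $H^{-1}g_x$ for all sampled cuts, before the loop of Algorithm 2 starts.

\emph{The loop.} By the Sherman--Morrison formula, $\tilde S$ is $S$ minus at most $m$ rank-one matrices, which we keep in factored form. Computing $\tilde Sg_x$ and testing a point for activity then costs $O(nm)$. The change of $\phi$ in an iteration is a combination of at most $m+1$ sampled gradients, so $\phi$ and $H^{-1}\phi$ are also updated in $O(nm)$ operations. The loop costs $O(Nbnm)=\tO(n^{1+4\theta})=\tO(n^2)$.

\emph{Level steps.} Let the columns of $C$ be a maximal subfamily of $(c_t)_{t\in\cT'}$ for which $C^\transp SC$ is invertible. The projection of $V$ onto $V''$ is $\Pi=SC(C^\transp SC)^{-1}C^\transp$. Applied in factored form, it splits a sample of $\cN(0,S)$ into its two components in $O(nm)$ operations. Each of the $b^3$ test points is then formed in $O(n)$ operations. The new matrix $S$ is $S-\Pi S$.

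\emph{Updates.} The matrices $H$, $H^{-1}$, and $S$ receive corrections of rank at most $m$. By the Woodbury formula, these need a bounded number of thin products and $O(nm^2+m^3)$ other operations. Computing $v_+$ and evaluating all slabs there costs $\tO(n^2)$.
\end{proof}

The unknown value $f_*$ is located by bisection on the target.

\algrule
\textbf{Algorithm 4: confidence interval of level $1-\eta$.}
\par\textbf{Initialization.} Set $\hat x=0$, ${\tt Up}=f(0)$, and ${\tt Low}=f(0)-LR$.
\par\textbf{Loop.} While ${\tt Up}-{\tt Low}>4\varepsilon$:
\begin{enumerate}
\item[1)] Make $\lceil\log_2(\Lambda/\eta)\rceil$ independent runs of Algorithm 3 with $\tau=({\tt Low}+{\tt Up})/2$, and call the oracle at their outputs.
\item[2)] If some output $x$ lies in $X$ and has $f(x)\le\tau+\varepsilon$, set $\hat x=x$ and ${\tt Up}=f(x)$. Otherwise set ${\tt Low}=\tau-\varepsilon$.
\end{enumerate}
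\par\textbf{Outputs:} $\hat x$ and $[{\tt Low},{\tt Up}]$.
\algrule

\begin{thm}\label{main}
Let Assumptions 1 and 2 hold, and fix $0<\theta\le1/6$ and $\bar\omega>\omega(3\theta)$. For every $0<\eta<1$, Algorithm 4 returns $\hat x\in X$ with $f(\hat x)={\tt Up}\le{\tt Low}+4\varepsilon$, and
$$\PP\big(f_*\in[{\tt Low},{\tt Up}]\big)\ge1-\eta .$$
It makes $\tO(n^{1+2\theta})$ oracle calls and $\tO(n^{1-\theta+\bar\omega})$ further operations. In particular:
\begin{itemize}
\item[(i)] for $\theta=1/6$, it makes $\tO(n^{4/3})$ calls and $\tO(n^{2.88})$ operations;
\item[(ii)] for $\theta\le1/10$, it makes $\tO(n^{1+2\theta})$ calls and $\tO(n^{3-\theta+c})$ operations, for every fixed $c>0$.
\end{itemize}
\end{thm}
\begin{proof}
Each pass through the loop multiplies ${\tt Up}-{\tt Low}$ by at most $3/4$, so there are at most $\Lambda$ passes. The inequality ${\tt Up}=f(\hat x)\ge f_*$ always holds. A pass can raise ${\tt Low}$ above $f_*$ only if $\tau>f_*+\varepsilon$ and all its runs fail. By Proposition \ref{quality}, this has conditional probability at most $\eta/\Lambda$. The cost follows from Lemma \ref{time}. Items (i) and (ii) follow from \eqref{fmm}, because $5/6+2.045<2.88$.
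\end{proof}

\begin{cor}\label{sfm}
A minimizer of the submodular function $F$ of Subsection \ref{examples} can be found with probability at least $1-\eta$ using $n^{7/3}\ln^{O(1)}(nF_{\max}/\eta)$ evaluations of $F$ and $n^{2.88}\ln^{O(1)}(nF_{\max}/\eta)$ further operations.
\end{cor}
\begin{proof}
Apply Theorem \ref{main}(i) to the Lov\'asz extension with $\varepsilon=1/8$. An oracle call takes $n$ evaluations and one sort. If $f(\hat x)\le\min F+1/2$, some set of the chain defined by $\hat x$ has value at most $\min F+1/2$. This set is a minimizer because $F$ is integer-valued.
\end{proof}

\section{Conclusion and future work}\label{concl}

General convex minimization with a known interior ball can be carried out to high accuracy in subcubic time. The saving comes from SMD runs whose oracle answers are all available in advance, so that their linear algebra can be done in one batch.

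Three questions remain. The first is whether subcubic time is possible with $\tO(n)$ oracle calls, rather than $\tO(n^{1+c})$. The second is the conjecture of \cite{JLSW} for feasibility, where no analogue of the nested sets $K_s$ is available. The third concerns implementation: our analysis assumes exact arithmetic, and the constants of Algorithm 3 are far too large for practical use. Algorithm 1 is simple enough to be tested numerically, which we have not done.

\section*{Appendix}

Lemma \ref{gauss} follows from two classical inequalities for the standard Gaussian measure $\Gamma$ of a Euclidean space. Ehrhard's inequality \cite{Ehrhard} states that, for compact convex sets $A_1,A_2$ with measures in $(0,1)$,
$$\Phi^{-1}\Big(\Gamma\big(\tfrac12A_1+\tfrac12A_2\big)\Big)\ge\tfrac12\Phi^{-1}(\Gamma(A_1))+\tfrac12\Phi^{-1}(\Gamma(A_2)).$$
The Gaussian isoperimetric inequality of Borell and Sudakov--Tsirelson, see \cite{Borell}, states that the closed $\delta$-neighborhood of a closed set of measure $h$ has measure at least $\Phi(\Phi^{-1}(h)+\delta)$.

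\begin{proof}[Proof of Lemma \ref{gauss}]
(i) If $\mu\notin K$, a hyperplane strictly separates $\mu$ from $K$, and $K$ has mass less than $1/2$ under $\cN(\mu,\Sigma)$. Hence $\mu\in K$, which settles the case $\Sigma'=0$.

For $\Sigma'\ne0$, let $\xi\sim\cN(0,\Sigma')$ and $\zeta\sim\cN(0,\Sigma-\Sigma')$ be independent. Let $A(w)$ be the intersection of $K-\mu-w$ with the range of $\Sigma'$, and put $h(w)=\PP(\xi\in A(w))$. Since $K$ is bounded, $h<1$ everywhere. By symmetry, $\E[h(\zeta)+h(-\zeta)]\ge1$, so some $w$ has $h(w)+h(-w)\ge1$. Both numbers then lie in $(0,1)$, and
$$\Phi^{-1}(h(w))+\Phi^{-1}(h(-w))\ge0 .$$
By convexity, $A(0)\supseteq\frac12A(w)+\frac12A(-w)$. Ehrhard's inequality gives $h(0)\ge1/2$.

(ii) We may assume that $0<h<1$. The derivative of $\ln\Phi$ is decreasing and exceeds $1/3$ at $\Phi^{-1}(3/4)$. So if $\Phi(\Phi^{-1}(h)+\delta)\le3/4$, then $\Phi(\Phi^{-1}(h)+\delta)\ge e^{\delta/3}h\ge(1+\delta/3)h$. The isoperimetric inequality completes the proof.
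\end{proof}

\end{document}
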